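\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\qed{\hfill \rule{4pt}{7pt}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\mst}{\operatorname{mst}}
\title{\bf The Steiner Partition Relaxation Has Integrality Gap\\ Less Than Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G=(V,E)$ be a graph with edge capacities, and let $R\subseteq V$ be a set of terminals. We prove that if every partition of $V$ into $p$ parts, each containing a terminal, is crossed by edges of total capacity at least $p-1$, then $G$ has a fractional packing of Steiner trees of value $21/38$. Equivalently, the Steiner partition relaxation introduced by Chopra and Rao in 1994 has integrality gap at most $38/21<1.81$. This settles whether that gap is less than $2$.
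\end{abstract}

\section{Introduction}

The Steiner tree problem asks for a shortest tree joining given terminals in a graph. Its packing counterpart asks how many such trees fit within given edge capacities, and describes the rate at which a message can be multicast by routing. When every vertex is a terminal, both problems are governed by vertex partitions, as shown by Tutte \cite{T}, Nash-Williams \cite{NW}, and Chopra \cite{C}. In general, cuts alone determine the optimum within a factor of $2$ \cite{GB}, and much work has gone into finding linear relaxations that do better. Chakrabarty, K\"onemann, and Pritchard \cite{CKP} recorded that none of the classical relaxations, including that of Chopra and Rao \cite{CR}, was known to have integrality gap below $2$. Such a bound is now available for the hypergraphic relaxations \cite{BGRS,CKP,GORZ}, and since 2024 for the weaker bidirected cut relaxation \cite{BGT}.

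This paper treats the relaxation of Chopra and Rao, which is weaker still. A {\em network} is a triple $\mathcal N=(G,R,c)$, where $G=(V,E)$ is a connected loopless graph, $R\subseteq V$ is a set of at least two terminals, and $c:E\to\mathbb R_+$ is a capacity function. A {\em Steiner partition} is a partition $\mathcal P$ of $V$ in which every part contains a terminal. Let $\delta(\mathcal P)$ be the set of edges joining different parts. We call $\mathcal N$ {\em partition-connected} if
\[c(\delta(\mathcal P))\ge|\mathcal P|-1\quad\text{for every Steiner partition }\mathcal P.\]
The {\em Steiner partition relaxation} minimizes $\sum_e c(e)\ell(e)$, for given lengths $\ell$, over all $c\ge0$ satisfying these inequalities. A {\em Steiner tree} is a subtree of $G$ containing $R$. A {\em fractional packing} assigns nonnegative weights to the Steiner trees so that those through each edge $e$ have total weight at most $c(e)$. Its {\em value} is the sum of all the weights.

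A network with a fractional packing of value $1$ is partition-connected. Conversely, the cut bound of \cite{GB} gives a packing of value $1/2$ in every partition-connected network. The issue is whether partitions with more than two parts improve this constant at all.

\vskip 3mm
\noindent{\bf Steiner Partition Problem.} {\em Is there a constant $\alpha>1/2$ such that every partition-connected network has a fractional packing of value $\alpha$? Equivalently, is the integrality gap of the Steiner partition relaxation less than $2$?}
\vskip 3mm

Li, Li, and Lau \cite{LLL} studied the same partition bound under the name of strength. They showed that the coded multicast rate lies between the fractional packing number and the strength, and that the latter two differ by a factor of at most $2$. To our knowledge, no smaller constant has been obtained. The closest results concern the bidirected cut relaxation. Byrka, Grandoni, and Traub \cite{BGT} bounded its gap by $1.9988$. Paschmanns and Traub \cite{PT} lowered this to $1.898$, and to $12/7$ on instances where a minimum spanning tree of the terminals is optimal. We answer the question affirmatively.

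\begin{theorem}\label{thm:main}
Every partition-connected network has a fractional packing of Steiner trees of value $21/38$.
\end{theorem}

The bidirected cut relaxation fixes a root in $R$, divides each $c(e)$ between the two orientations of $e$, and requires one unit to leave every vertex set that contains a terminal but not the root. Summing over the parts of a Steiner partition shows that its solutions are partition-connected. The converse fails, so the bounds of \cite{BGT,PT} do not apply to our problem. For instance, take a $6$-cycle whose vertices are alternately terminals and nonterminals, and add a triangle on the nonterminals. Capacity $1/2$ on the cycle and $1/4$ on the triangle gives a partition-connected network of total capacity $15/4$. The bidirected relaxation needs total capacity $4$, because the two nonroot terminals and their closed neighborhoods have pairwise disjoint sets of outgoing arcs.

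On the other hand, Theorem \ref{thm:main} does apply to the bidirected cut relaxation. As a by-product, it replaces $1.898$ by $38/21$ for that gap, and hence for the coding advantage of undirected multicast \cite{AC}. We do not determine the exact gap of the partition relaxation; Vicari's examples \cite{V} show that it is at least $6/5$.

Packings are related to lengths by the following form of linear programming duality (see, for instance, Jain, Mahdian, and Salavatipour \cite{JMS}). Let $\opt(\ell)$ be the minimum length of a Steiner tree.

\begin{theorem}\label{thm:dual}
A network has a fractional packing of value $\alpha\ge0$ if and only if $\alpha\cdot\opt(\ell)\le\sum_{e\in E}c(e)\ell(e)$ for every $\ell:E\to\mathbb R_+$.
\end{theorem}

Let $\mst(\ell)$ be the minimum length of a spanning tree of the complete graph on $R$, where pairs are given their distances in $G$. By Theorem \ref{thm:dual}, the first assertion below implies Theorem \ref{thm:main}. The second extends the $12/7$ bound of \cite{PT} to the partition relaxation.

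\begin{theorem}\label{thm:length}
For every partition-connected network and every $\ell:E\to\mathbb R_+$,
\[\opt(\ell)\le\frac{38}{21}\sum_{e\in E}c(e)\ell(e).\]
If $\opt(\ell)=\mst(\ell)$, then $38/21$ can be replaced by $12/7$.
\end{theorem}

Our method comes from the proof of the Langberg--M\'edard conjecture by Cai, Han, Yang, and Zang \cite{CHYZ}. They replace two distance functions by their half-sum and half-difference, whose absolute changes along an edge add up to at most its length. The level sets of both can then be charged to the edge at once. They obtain their functions by prescribing values and applying McShane's extension formula \cite{M}. We carry this out near each place where two clusters of terminals meet. There the half-sum describes the outer boundary of the two clusters, and the half-difference describes a wall between them. A cut argument pays for this wall once for each cluster, whereas a partition pays for it only once.

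Growing clusters over time is the moat method of \cite{AKR,GW}. The idea of postponing their mergers is from \cite{BGT}, and the constant $7/12$ that we reach appears in \cite{PT} for directed moats.

Section 2 turns the partition inequalities into length bounds and lists the properties needed of one auxiliary function. Section 3 obtains its prescribed values from a linear program on triples of terminals, which also yields a short Steiner tree. Section 4 constructs the function and proves Theorem \ref{thm:length}.

\section{Partition Bounds and the Required Function}

Fix a partition-connected network and a length function $\ell$. By continuity we may assume that $\ell$ is positive. We omit $\ell$ from $\opt$ and $\mst$, and put $L:=\sum_e c(e)\ell(e)$.

Let $\Gamma$ be the metric space obtained by regarding each edge $e$ as a closed segment of length $\ell(e)$, and let $d$ be its shortest-path distance. Derivatives and integrals along an edge are taken with respect to length. The area formula in dimension one \cite[3.2.3]{F} says that, for a Lipschitz function $f$ on an edge $e$ and a Borel set $Y\subseteq e$,

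\vskip 1.5mm
{\bf (2.1)} $\displaystyle\int_{\mathbb R}\bigl|\{v\in Y:f(v)=t\}\bigr|\,dt=\int_Y|f'|$.
\vskip 1.5mm

Part (i) of the next lemma is our only use of partition-connectivity. Part (ii) is the known bound of \cite{GB}.

\begin{lemma}\label{lem:sep}
The network has the following properties.
\begin{itemize}
\item[(i)] Let $X\subseteq\Gamma$. If there are $N$ terminals such that every curve in $\Gamma$ joining two of them meets $X$, then $\sum_e c(e)\,|X\cap e|\ge N-1$.
\item[(ii)] $\mst\le2L$.
\end{itemize}
\end{lemma}

{\bf Proof}. (i) Let $F$ be the set of edges meeting $X$. The $N$ terminals lie in distinct components of $G-F$. Attach all other components to one of these. This gives a Steiner partition $\mathcal P$ with $N$ parts and $\delta(\mathcal P)\subseteq F$. Hence $c(F)\ge N-1$.

(ii) For $t>0$, join two terminals if their distance is less than $2t$, and let $N(t)$ be the number of components of the resulting graph. A curve that starts in $R$ and avoids $\{v:d(v,R)=t\}$ stays in the union of the open balls of radius $t$ about the terminals. So it cannot join terminals of different components. By (i) and (2.1), we have $L\ge\int_0^\infty(N(t)-1)\,dt$. By Kruskal's algorithm, this integral equals $\mst/2$. \qed\\

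To improve on this argument we keep clusters apart after they touch. A {\em hierarchy} is obtained by splitting $R$ into two nonempty sets, and continuing until only singletons remain. Each set $C$ that is split is a {\em node}, and its two pieces $A_C,B_C$ are its {\em children}. Each node carries a weight $\lambda_C\ge0$, with $\lambda_C\le\lambda_D$ whenever $C\subseteq D$.

For distinct terminals $p,q$, let $C(p,q)$ be the unique node having $p$ and $q$ in different children. Put $\lambda(p,q):=\lambda_{C(p,q)}$ and $\lambda(p,p):=0$. The monotonicity of the weights gives

\vskip 1.5mm
{\bf (2.2)} $\lambda(p,q)\ge\lambda_C$ whenever some child of $C$ contains exactly one of $p,q$.
\vskip 1.5mm

\noindent We call the hierarchy {\em admissible} if, for all $v\in\Gamma$ and all $p,q,r\in R$, not necessarily distinct,

\vskip 1.5mm
{\bf (2.3)} $d(v,p)+d(v,q)+d(v,r)\ge12\lambda(p,q)+12\min\{\lambda(p,r),\lambda(q,r)\}$.
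\vskip 1.5mm

\noindent For each node $C$ of an admissible hierarchy, define

\vskip 1.5mm
$\bullet$ $Q_C(v):=\frac12\,[d(v,A_C)+d(v,B_C)]$,
\vskip 1.5mm
$\bullet$ $U_C(v):=\frac12\,[d(v,B_C)-d(v,A_C)]$,
\vskip 1.5mm
$\bullet$ $Z_C:=\{v\in\Gamma:Q_C(v)+2|U_C(v)|<8\lambda_C\}$.
\vskip 1.5mm

\noindent The open set $Z_C$, which may be empty, will contain the walls between $A_C$ and $B_C$. By a {\em nearest terminal} of $v$ we mean any $p\in R$ with $d(v,p)=d(v,R)$.

\begin{lemma}\label{lem:zone}
Each node $C$ of an admissible hierarchy has the following properties.
\begin{itemize}
\item[(i)] $Q_C$ is $1$-Lipschitz, and $|Q_C'|+|U_C'|\le1$ almost everywhere on each edge;
\item[(ii)] $Q_C\ge6\lambda_C$ on $\Gamma$; and
\item[(iii)] if $v\in Z_C$, then every nearest terminal of $v$ belongs to $C$.
\end{itemize}
\end{lemma}

{\bf Proof}. (i) The functions $d(\cdot,A_C)$ and $d(\cdot,B_C)$ are $1$-Lipschitz, and hence so is their average. Apply the identity $\frac12|\xi+\eta|+\frac12|\xi-\eta|=\max\{|\xi|,|\eta|\}$ to their derivatives, as in \cite[Lemma 2.4]{CHYZ}.

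(ii) Taking $v=r=p$ in (2.3) gives $d(p,q)\ge12\lambda_C$ for all $p\in A_C$ and $q\in B_C$. Now use the triangle inequality.

(iii) Choose $p\in A_C$ and $q\in B_C$ closest to $v$, and let $r\in R\setminus C$. By (2.2) and (2.3),
\[d(v,r)\ge24\lambda_C-2Q_C(v)>8\lambda_C>Q_C(v)\ge\min\{d(v,p),d(v,q)\}.\]
So $r$ is not a nearest terminal of $v$. \qed\\

We shall replace the function $d(\cdot,R)$ in the proof of Lemma \ref{lem:sep}(ii) by a function that differs from $Q_C$ by a constant on each $Z_C$. By Lemma \ref{lem:zone}(i), this leaves room for the level sets of $U_C$.

\begin{lemma}\label{lem:cert}
Let an admissible hierarchy be given. Suppose that the sets $Z_C$ are pairwise disjoint and that a $1$-Lipschitz function $h:\Gamma\to\mathbb R$ satisfies the following conditions:
\begin{itemize}
\item[(i)] $h=0$ on $R$;
\item[(ii)] $h=Q_C-\lambda_C$ on $Z_C$, for each node $C$; and
\item[(iii)] if each child of $C$ contains a nearest terminal of $v$, and $h(v)<7\lambda_C$, then $v\in Z_C$.
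\end{itemize}
Then $7\sum_C\lambda_C\le L$.
\end{lemma}

{\bf Proof}. Fix $t>0$. Call a node $C$ {\em live} if $7\lambda_C>t$, and call terminals $p,q$ {\em equivalent} if $7\lambda(p,q)\le t$. Every node containing a live node is live. So this is an equivalence relation, whose classes are the pieces left after splitting the live nodes only. The number $N(t)$ of classes is one more than the number of live nodes.

For each live node $C$, put $\sigma_C:=\frac12(7\lambda_C-t)>0$ and
\begin{align*}
O_C&:=\{v:Q_C(v)<t+\lambda_C,\ |U_C(v)|<\sigma_C\},\\
Y_C^{\pm}&:=\{v:Q_C(v)<t+\lambda_C,\ U_C(v)=\pm\sigma_C\}.
\end{align*}
All three sets lie in $Z_C$, since $t+\lambda_C+2\sigma_C=8\lambda_C$. In particular, the open sets $O_C$ are pairwise disjoint. We first prove two claims.

\vskip 1mm
(1) If $v\in O_C$, then the terminals of $B_C$ closest to $v$ are all equivalent.
\vskip 1mm

Suppose that two of them, $p$ and $q$, are not. Then $\lambda(p,q)>t/7$. Let $r$ be a terminal of $A_C$ closest to $v$. The left side of (2.3) equals $3Q_C(v)+U_C(v)$, so
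\[\tfrac{12}{7}t+12\lambda_C<3Q_C(v)+U_C(v)<3(t+\lambda_C)+\sigma_C=\tfrac52t+\tfrac{13}{2}\lambda_C.\]
This gives $7\lambda_C<t$, although $C$ is live. Hence (1) holds.

\vskip 1mm
(2) If $h(v)<t$ and $v$ lies in no $O_C$, then the nearest terminals of $v$ are all equivalent.
\vskip 1mm

Suppose that two of them, $p$ and $q$, are not. Then $C:=C(p,q)$ is live and $U_C(v)=0$. By (iii) we have $v\in Z_C$, and by (ii) we have $Q_C(v)=h(v)+\lambda_C<t+\lambda_C$. So $v\in O_C$, a contradiction. Hence (2) holds.

\vskip 1mm
Put $X^{\pm}:=h^{-1}(t)\cup\bigcup_{C\text{ live}}Y_C^{\pm}$ and $\Omega:=\{v:h(v)<t\}\setminus X^+$. We label each $v\in\Omega$ by an equivalence class. If $v\in O_C$, its label is the class given by (1). If $v$ lies in no $O_C$, its label is the class given by (2).

\vskip 1mm
(3) The label is locally constant on $\Omega$.
\vskip 1mm

Let $v\in\Omega$, and let $v'\in\Omega$ be sufficiently close to $v$. In any set of terminals, those closest to $v'$ are then among those closest to $v$. This shows that the two labels agree if $v$ lies in some $O_C$, since $O_C$ is open. It also shows that they agree if neither point lies in any $O_C$.

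It remains to treat the case in which $v$ lies in none of these sets and $v'\in O_C$. As $v'$ is sufficiently close to $v$, the point $v$ lies in the closure of $O_C$. By (ii) and continuity, $Q_C(v)=h(v)+\lambda_C<t+\lambda_C$ and $|U_C(v)|\le\sigma_C$. Since $v\notin O_C\cup Y_C^+$, it follows that $v\in Y_C^-$. Thus $v\in Z_C$ and $d(v,B_C)<d(v,A_C)$. By Lemma \ref{lem:zone}(iii), the nearest terminals of $v$ are exactly the terminals of $B_C$ closest to $v$. So the labels agree again, and (3) holds.

\vskip 1mm
For a live node $C$, condition (ii) and Lemma \ref{lem:zone}(ii) give $h\ge5\lambda_C>0$ on $Z_C$. So $Z_C$ contains no terminal, by (i). Consequently each terminal lies in $\Omega$ and is labeled by its own class. A curve that starts at a terminal and avoids $X^+$ stays in $\Omega$, and its label is constant by (3). Therefore every curve joining inequivalent terminals meets $X^+$. Exchanging the roles of $A_C$ and $B_C$ at every node proves the same for $X^-$.

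Apply Lemma \ref{lem:sep}(i) to $X^+$ and to $X^-$, and average the two inequalities. The sets $Y_C^+$ and $Y_C^-$ are disjoint, and $7\lambda_C-2|U_C|=t$ on both. Hence
\[N(t)-1\le\sum_ec(e)\Bigl(\bigl|\{v\in e:h(v)=t\}\bigr|+\frac12\sum_C\bigl|\{v\in e\cap Z_C:7\lambda_C-2|U_C(v)|=t\}\bigr|\Bigr),\]
where $C$ now ranges over all nodes. Integrating over $t>0$ and using (2.1), we get
\[7\sum_C\lambda_C\le\sum_ec(e)\Bigl(\int_e|h'|+\sum_C\int_{e\cap Z_C}|U_C'|\Bigr).\]
The sets $Z_C$ are open and disjoint. On $Z_C$ the total integrand is $|Q_C'|+|U_C'|$, and outside all these sets it is $|h'|$. In either case it is at most $1$ almost everywhere. So the right side is at most $L$. \qed

\section{Prescribed Values from Terminal Triples}

Conditions (i) and (ii) of Lemma \ref{lem:cert} prescribe values of $h$ once a hierarchy has been chosen. We want its total weight to be large compared with $\opt$. Since (2.3) involves three terminals at a time, we use Steiner trees assembled from pairs and triples, as Zelikovsky \cite{Z} did.

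An induction requires a slightly more general setting. Let $S$ be a finite set, and let $\mathcal K$ be a finite family of nonempty subsets of $S$ of size at most three, with repetitions allowed. Each member $K$ has a cost $w(K)>0$. We assume that $\mathcal K$ {\em connects} $S$, that is, the hypergraph $(S,\mathcal K)$ is connected. For a partition $\pi$ of $S$, let $\rho_\pi(K)$ be the number of parts meeting $K$, minus one. Let $\tau$ be the common optimum of the dual programs
\begin{align*}
\text{(P)}\quad&\min\Bigl\{\sum_Kw(K)x_K:\ x\ge0,\ \sum_K\rho_\pi(K)x_K\ge|\pi|-1\text{ for all }\pi\Bigr\},\\
\text{(D)}\quad&\max\Bigl\{\sum_\pi(|\pi|-1)y_\pi:\ y\ge0,\ \sum_\pi\rho_\pi(K)y_\pi\le w(K)\text{ for all }K\Bigr\},
\end{align*}
where $\pi$ ranges over the partitions with at least two parts.

Program (P) is the hypergraphic relaxation of K\"onemann, Pritchard, and Tan \cite{KPT}, restricted to sets of size at most three. The uncrossing of its partitions was developed in \cite{CKP}. As noted there, (P) is essentially a case of Vande Vate's fractional matroid matching program, whose half-integrality is known \cite{VV,GP}. Lemma \ref{lem:chain} and the counting in Case 2 of Lemma \ref{lem:three} rederive the part of this theory that we need. A {\em chain} is a set of partitions totally ordered by refinement.

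\begin{lemma}\label{lem:chain}
Program {\rm(D)} has an optimal solution whose support is a chain.
\end{lemma}

{\bf Proof}. The feasible region is compact because $\mathcal K$ connects $S$. Among the optimal solutions, choose $y$ to maximize $\Phi(y):=\sum_\pi(|\pi|-1)^2y_\pi$. Suppose that its support contains incomparable partitions $\pi,\pi'$. Let $\mu$ be their coarsest common refinement, and let $\nu$ be their finest common coarsening. Then

\vskip 1mm
(1) $|\mu|+|\nu|\ge|\pi|+|\pi'|$ and $|\mu|>\max\{|\pi|,|\pi'|\}$.
\vskip 1mm

Indeed, the bipartite graph joining each part of $\pi$ to the parts of $\pi'$ that it meets has $|\pi|+|\pi'|$ vertices, $|\mu|$ edges, and $|\nu|$ components. The second inequality follows from incomparability. Moreover,

\vskip 1mm
(2) $\rho_\mu(K)+\rho_\nu(K)\le\rho_\pi(K)+\rho_{\pi'}(K)$ for each $K\in\mathcal K$.
\vskip 1mm

To see this, consider the partitions that $\pi$ and $\pi'$ induce on $K$. If they are comparable, then $\mu$ induces the finer one and $\nu$ induces a coarsening of the other. If they are not, then they are two different splits of a three-element set, and (2) reads $2+0\le1+1$.

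Move a small weight $\varepsilon$ from each of $\pi,\pi'$ to each of $\mu,\nu$, omitting $\nu$ if it has only one part. By (2) the new solution is feasible, and by (1) it is optimal. By (1) and the strict convexity of the square, $\Phi$ increases. This is a contradiction. \qed\\

The next lemma converts two copies of a fractional solution into three integral families. None of them need connect $S$, but we shall see that one spanning tree suffices to complete all three.

\begin{lemma}\label{lem:three}
There are subfamilies $\mathcal T_1,\mathcal T_2,\mathcal T_3$ of $\mathcal K$ with the following properties:
\begin{itemize}
\item[(i)] $w(\mathcal T_1)+w(\mathcal T_2)+w(\mathcal T_3)\le2\tau$; and
\item[(ii)] if $f_i:S\to\mathbb R$ is constant on each member of $\mathcal T_i$ for $i=1,2,3$, and $f_1+f_2+f_3$ is constant on $S$, then each $f_i$ is constant on $S$.
\end{itemize}
\end{lemma}

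{\bf Proof}. The value $\tau$ is continuous in $w$, and there are finitely many choices of subfamilies. So we may assume that the costs $w(K)$ are linearly independent over $\mathbb Q$. We use induction on $|S|$. If $|S|=1$, take three empty families. Otherwise let $x$ be an optimal solution of (P).

\vskip 1mm
{\bf Case 1.} $x_K\ge1$ for some $K$.
\vskip 1mm

Singletons do not contribute to the constraints, so $|K|\ge2$ by optimality. Shrink $K$ to a single element, and replace each member of $\mathcal K$ by its image, keeping its cost. Resetting $x_K$ to $0$ gives a feasible solution of the new program, of cost at most $\tau-w(K)$. Take the three families supplied by induction, return to the original members, and add $K$ to the first two families. Then (i) holds. In (ii), the functions $f_1$ and $f_2$ are constant on $K$, and hence so is $f_3$. All three are therefore functions on the shrunken set, and they are constant by induction.

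\vskip 1mm
{\bf Case 2.} $x_K<1$ for all $K$.
\vskip 1mm

Let $\mathcal M$ be the support of $x$, and let $y$ be as in Lemma \ref{lem:chain}. List the support of $y$ as $\pi_1,\ldots,\pi_m$, from finest to coarsest, and put $\pi_{m+1}:=\{S\}$. Write $\rho_j:=\rho_{\pi_j}$ and $y_j:=y_{\pi_j}$. Complementary slackness gives

\vskip 1mm
(1) $w(K)=\sum_{j=1}^m\rho_j(K)y_j$ for each $K\in\mathcal M$, and
\vskip 1mm
(2) $\sum_{K\in\mathcal M}\rho_j(K)x_K=|\pi_j|-1$ for $1\le j\le m+1$.
\vskip 1mm

By (1), the costs of the members of $\mathcal M$ lie in the rational span of $m$ numbers. Hence $|\mathcal M|\le m$.

For $1\le j\le m$, put $a_j(K):=\rho_j(K)-\rho_{j+1}(K)\ge0$ and $n_j:=|\pi_j|-|\pi_{j+1}|\ge1$. By (2), we have $\sum_{K\in\mathcal M}a_j(K)x_K=n_j$. Since every $x_K<1$, the integer $\sum_{K\in\mathcal M}a_j(K)$ is at least $n_j+1$. Thus
\[2m\le\sum_{j=1}^m(n_j+1)\le\sum_{j=1}^m\sum_{K\in\mathcal M}a_j(K)=\sum_{K\in\mathcal M}\rho_1(K)\le2|\mathcal M|\le2m,\]
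and equality holds throughout. In particular $n_j=1$, so $\pi_{j+1}$ arises from $\pi_j$ by merging two parts. Say that $K$ {\em serves} $j$ if it meets both of these parts. Then $a_j(K)=1$ if $K$ serves $j$, and $a_j(K)=0$ otherwise. The other equalities now give

\vskip 1mm
(3) each index is served by exactly two members of $\mathcal M$, and each $K\in\mathcal M$ serves exactly $\rho_1(K)=2$ indices.
\vskip 1mm

It follows that $\sum_{K\in\mathcal M}\rho_j(K)=2(m-j+1)=2(|\pi_j|-1)$. So $w(\mathcal M)=2\tau$ by (1). Also, the constraint of (P) for the partition into singletons, together with (2) and (3), gives $|S|-1\le2\sum_Kx_K=|\pi_1|-1$. Hence $\pi_1$ is the partition into singletons.

Call two members of $\mathcal M$ adjacent if they serve a common index. By (3), this graph has maximum degree at most two, so it has a proper coloring with three colors. Let $\mathcal T_1,\mathcal T_2,\mathcal T_3$ be the color classes. Then (i) holds.

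To prove (ii), we show by induction on $j$ that $f_1,f_2,f_3$ are constant on every part of $\pi_j$. This is trivial for $j=1$. Suppose that it holds for some $j\le m$. The two members serving $j$ have different colors, so two of the functions are constant on the union of the two parts being merged. The third is then constant there as well, since the sum is constant. The case $j=m+1$ is (ii). \qed\\

From now on, let $S:=R$, let $\mathcal K$ consist of all pairs and triples of terminals, and put
\[w(K):=\min_{v\in\Gamma}\sum_{p\in K}d(v,p).\]
The sum is concave along each edge, so its minimum is attained at a vertex. Hence $K$ lies in a connected subgraph of $G$ of length at most $w(K)$. The symbol $\tau$ now refers to this instance. The next proof uses the classical determinant argument for exchanging subsets of bases (compare Greene \cite{Gr}).

\begin{lemma}\label{lem:tree}
The inequality $3\opt\le2\tau+\mst$ holds.
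\end{lemma}

{\bf Proof}. Let $T$ be the edge set of a minimum spanning tree on $R$. Fix $r\in R$, and let $W$ be the space of real functions on $R$ that vanish at $r$. Orient the edges of $T$ arbitrarily. The coordinates $f(p)-f(q)$, for $pq\in T$, identify $W$ with $\mathbb R^T$.

Take $\mathcal T_1,\mathcal T_2,\mathcal T_3$ from Lemma \ref{lem:three}. Let $W_i$ consist of the functions in $W$ that are constant on each member of $\mathcal T_i$. By Lemma \ref{lem:three}(ii), the sum $W_1+W_2+W_3$ is direct. Form a matrix with columns indexed by $T$ whose rows come in three blocks, the $i$th being a basis of $W_i$. The rows are linearly independent, so some square submatrix using all of them is nonsingular. The Laplace expansion of its determinant along the three blocks has a nonzero term. So there are pairwise disjoint sets $F_1,F_2,F_3\subseteq T$ such that the $i$th block is nonsingular on the columns $F_i$. (If $W_i=0$, then $F_i=\emptyset$.)

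Thus no nonzero function in $W_i$ is constant on every edge of $F_i$. It follows that $\mathcal T_i\cup F_i$ connects $R$, for otherwise the indicator of a component not containing $r$ would be such a function. Therefore $\opt\le w(\mathcal T_i)+\sum_{pq\in F_i}d(p,q)$. Add these three inequalities and use Lemma \ref{lem:three}(i). \qed\\

The dual program supplies the hierarchy.

\begin{lemma}\label{lem:hier}
There is an admissible hierarchy with $12\sum_C\lambda_C=\tau$.
\end{lemma}

{\bf Proof}. Let $n:=|R|$, and take $y$ from Lemma \ref{lem:chain}. Extend its support to a maximal chain $\pi_1,\ldots,\pi_n$, where $\pi_1$ consists of singletons and $\pi_n=\{R\}$. For $j<n$, write $y_j:=y_{\pi_j}$, and let $C_j$ be the part of $\pi_{j+1}$ formed by merging two parts of $\pi_j$. Take these two parts as the children of $C_j$, and set
\[12\lambda_{C_j}:=y_1+\cdots+y_j.\]
This defines a hierarchy. Since $|\pi_j|-1=n-j$, we have $12\sum_C\lambda_C=\sum_j(n-j)y_j=\tau$.

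The partitions in the chain that separate two terminals $p,q$ form an initial segment, of total weight $12\lambda(p,q)$. Hence those that separate $r$ from both $p$ and $q$ have total weight $12\min\{\lambda(p,r),\lambda(q,r)\}$. Let $K:=\{p,q,r\}$. The number $\rho_\pi(K)$ counts one if $\pi$ separates $p$ from $q$, and one more if $\pi$ separates $r$ from both. So the right side of (2.3) equals $\sum_j\rho_{\pi_j}(K)y_j$. This is $0$ if $|K|=1$. Otherwise it is at most $w(K)$, which is at most the left side of (2.3). \qed

\section{Proof of the Main Theorem}

Fix the hierarchy of Lemma \ref{lem:hier}. The required function must equal $0$ on $R$ and $Q_C-\lambda_C$ on each $Z_C$. Following McShane's formula, define
\[h_C(v):=\inf_{z\in Z_C}\bigl(Q_C(z)-\lambda_C+d(z,v)\bigr)\quad\text{and}\quad h(v):=\min\Bigl\{d(v,R),\ \min_Ch_C(v)\Bigr\},\]
where $h_C:=+\infty$ if $Z_C$ is empty. We have to show that the values prescribed for one node do not override those prescribed for another. The next estimate does so, whatever the ratio of their weights.

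\begin{lemma}\label{lem:compare}
Suppose that the node $C$ contains a nearest terminal of $v$, and put
\[m_C(v):=3\lambda_C+\tfrac12Q_C(v)-|U_C(v)|.\]
Then $d(v,R)\ge m_C(v)$, and $h_D(v)\ge m_C(v)$ for every node $D\ne C$.
\end{lemma}

{\bf Proof}. Write $Q:=Q_C(v)$ and $U:=|U_C(v)|$. The distances from $v$ to the two children of $C$ are $Q-U$ and $Q+U$, and the smaller one is $d(v,R)$. Since $Q\ge6\lambda_C$ by Lemma \ref{lem:zone}(ii), the first assertion follows.

Let $D\ne C$ and $z\in Z_D$, and put $H:=Q_D(z)-\lambda_D+d(z,v)$. The function $Q_D$ is $1$-Lipschitz and $Q_D(v)\ge d(v,R)$. Hence

\vskip 1mm
(1) $H\ge Q_D(v)-\lambda_D\ge Q-U-\lambda_D$.
\vskip 1mm

Choose $p\in A_D$ and $q\in B_D$ closest to $z$. Since $C(p,q)=D\ne C$, some child of $C$ contains neither $p$ nor $q$. Let $r$ be a terminal of this child closest to $v$. Then $d(z,r)\le d(z,v)+Q+U$. By (2.2), both $\lambda(p,r)$ and $\lambda(q,r)$ are at least $\lambda_C$. So (2.3), applied at $z$, gives
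\[2Q_D(z)+d(z,v)+Q+U\ge12\lambda_D+12\lambda_C.\]
Since $Q_D(z)<8\lambda_D$, we also have $2Q_D(z)+d(z,v)=H+Q_D(z)+\lambda_D\le H+9\lambda_D$. Therefore

\vskip 1mm
(2) $H\ge12\lambda_C+3\lambda_D-Q-U$.
\vskip 1mm

Adding three times (1) to (2) eliminates $\lambda_D$ and gives $4H\ge12\lambda_C+2Q-4U=4m_C(v)$. Taking the infimum over $z$ proves the second assertion. \qed

\begin{lemma}\label{lem:h}
The sets $Z_C$ and the function $h$ satisfy all the hypotheses of Lemma \ref{lem:cert}.
\end{lemma}

{\bf Proof}. By Lemma \ref{lem:zone}(ii), we have $0\le h\le d(\cdot,R)$, which gives condition (i). As a finite-valued infimum of $1$-Lipschitz functions, $h$ is $1$-Lipschitz. Since $Q_C$ is $1$-Lipschitz,

\vskip 1mm
(1) $h_C\ge Q_C-\lambda_C$ on $\Gamma$, with equality on $Z_C$.
\vskip 1mm

Let $v\in Z_C$. By Lemma \ref{lem:zone}(iii), Lemma \ref{lem:compare} applies to $C$ and $v$. By (1),
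\[m_C(v)-h_C(v)=\tfrac12\bigl(8\lambda_C-Q_C(v)-2|U_C(v)|\bigr)>0.\]
Hence $h_C(v)<d(v,R)$, and $h_C(v)<h_D(v)$ for all $D\ne C$. This proves condition (ii). It also shows that $v$ determines $C$, so the sets $Z_C$ are pairwise disjoint.

Finally, suppose that each child of $C$ contains a nearest terminal of $v$, and that $v\notin Z_C$. Then $U_C(v)=0$ and $Q_C(v)\ge8\lambda_C$. So $m_C(v)\ge7\lambda_C$, and $h_C(v)\ge7\lambda_C$ by (1). Lemma \ref{lem:compare} now gives $h(v)\ge7\lambda_C$. This proves condition (iii). \qed\\

It remains to combine the estimates.

\vskip 1mm
{\bf Proof of Theorem \ref{thm:length}.} Lemmas \ref{lem:cert}, \ref{lem:hier}, and \ref{lem:h} give $\tau=12\sum_C\lambda_C\le\frac{12}{7}L$. By Lemmas \ref{lem:tree} and \ref{lem:sep}(ii),
\[\opt\le\frac23\,\tau+\frac13\mst\le\frac87L+\frac23L=\frac{38}{21}L.\]
If $\opt=\mst$, then Lemma \ref{lem:tree} gives $\opt\le\tau\le\frac{12}{7}L$. \qed

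\end{document}
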